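\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\ints}{\mathbb{Z}}
\newcommand{\cplx}{\mathbb{C}}
\newcommand{\hfr}{\mathfrak{h}}
\newcommand{\oscr}{\mathcal{O}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\zz}{\mathsf{z}}
\newcommand{\eu}{\mathrm{eu}}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\irr}{Irr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{subsection}

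\begin{document}

\title[Supports and Harish-Chandra Series]{Supports and Harish-Chandra Series in Rational Cherednik Categories $\oscr$ for All Complex Reflection Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an arbitrary complex reflection group $W$ and an arbitrary parameter $c$, we determine the refined filtration by supports of $\oscr_c(W,\hfr)$ introduced by Losev and Shelley-Abrahamson. The support and the Harish-Chandra series of each irreducible module are characterized by the solvability of explicit linear systems built from characters of $W$. In particular we obtain a necessary and sufficient condition for finite-dimensionality which involves only $c$, the character table and the eigenvalues of the elements of $W$. We also prove that the 2-cocycle in the generalized Hecke algebra of a series is always trivial, that this algebra is the semidirect product of a finite group and the Hecke algebra of a complex reflection group, and that its parameters are given by a closed formula.
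\end{abstract}

\tableofcontents

\section{Introduction}

Let $W$ be a complex reflection group acting on $\hfr$ without nonzero fixed vectors, and let $c$ be a class function on its reflections. The irreducible modules $L(\lambda)$ in the category $\oscr_c(W,\hfr)$ of the rational Cherednik algebra $H_c(W,\hfr)$ are indexed by $\lambda\in\irr W$ \cite{GGOR}. Each is supported on $W\hfr^{W'}$ for some parabolic subgroup $W'$ \cite{BE}. A basic problem is to find $W'$ from $\lambda$ and $c$, and in particular to decide when $L(\lambda)$ is finite-dimensional.

Losev and Shelley-Abrahamson \cite{LS} sorted the irreducible modules into Harish-Chandra series, labeled by pairs $(W',L)$ with $L$ a finite-dimensional irreducible module for the Cherednik algebra of $W'$. The members of a series correspond to the irreducible modules of a generalized Hecke algebra $\hcal(c,W',L,W)$, whose dimension is the order of the inertia group $I\subset N_W(W')/W'$ of $L$. They found a presentation of this algebra provided that $W$ is a Coxeter group or that a certain 2-cocycle is trivial on the reflection subgroup $I^{ref}\subset I$. For Coxeter groups their main theorem \cite[Theorem 4.2.14]{LS} identifies it with the semidirect product of a finite group and an Iwahori-Hecke algebra. Computing the parameters case by case, they counted the irreducible modules of each support in the exceptional Coxeter types. Such counts do not by themselves say which $L(\lambda)$ has which support.

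We strengthen these results in two ways, for every $W$ and every $c$. First, we determine the members of each series, and not only their number. Let $h_\lambda$ be the lowest Euler weight of $L(\lambda)$, an explicit linear function of $c$, and write $\lambda>\tau$ if $h_\lambda-h_\tau\in\ints_{>0}$. We prove (Corollary \ref{fd-cor}) that \emph{$L(\tau)$ is finite-dimensional if and only if there are complex numbers $a_\lambda$ such that}
\begin{equation}\label{criterion}
\tau(g)+\sum_{\lambda>\tau}a_\lambda\,\lambda(g)\,\zeta^{h_\lambda-h_\tau}=0
\quad\text{for all $g\in W$ and all eigenvalues $\zeta$ of $g$ on $\hfr$.}
\end{equation}
Necessity follows at once from the graded character. The content of the statement is that a \emph{virtual} module whose graded character has no poles involves only finite-dimensional irreducibles. When eigenvalues are replaced by chains of eigenvectors, one obtains linear systems of the same kind that determine the support (Theorem \ref{support-thm}) and the series (Theorem \ref{series-thm}) of every $L(\tau)$.

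Second, we extend the description of the generalized Hecke algebras to all complex reflection groups. The cocycle is always trivial, so the presentation of \cite{LS} holds unconditionally, and
$$\hcal(c,W',L,W)\cong (I/I^{ref})\ltimes \mathsf H_q(I^{ref})$$
(Theorem \ref{hecke-thm}). The parameter $q$ is given by a closed formula in terms of characters of finite groups and any one solution of \eqref{criterion} for $W'$ (Theorem \ref{parameter-thm}).

Section \ref{background} collects the results that we quote. Section \ref{supports} treats supports and series, without any use of the classification of reflection groups. Section \ref{hecke} treats the generalized Hecke algebras and ends with examples. We do not compute decomposition numbers, and we do not tabulate the solutions of our linear systems for the exceptional groups.

Supports were known for the groups $G(\ell,1,n)$ by work of Shan--Vasserot \cite{SV} and Losev \cite{Lo2}, and for $L(\mathrm{triv})$ by work of Etingof \cite{Et} and Griffeth--Juteau \cite{GJ}. They can also be read off wherever characters have been computed, as in Norton's work \cite{No1} on exceptional Coxeter groups. Norton \cite{No2} settled the case $(E_8,c=1/3)$ left open in \cite{LS}, and Murin and Shelley-Abrahamson \cite{MS} found the remaining Hecke parameters in type $B$. For general $W$ and $\tau$ the closest earlier result is the necessary condition of Griffeth, Gusenbauer, Juteau and Lanini \cite{GGJL}; see Remark \ref{ggjl}. To our knowledge no numerical condition was known that is both necessary and sufficient in this generality.

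Several of our tools have precedents. The induction on eigenvalue multiplicities in Section \ref{fd-section} is adapted from the study of traces by Konstein and Tyutin \cite{KT}. Graded characters are treated as twisted traces in \cite{ES}, and the idea of detecting finite-dimensional modules through traces and $K$-theory appears in \cite{BL}. Chains of eigenspaces are used for Coxeter groups by He and Nie \cite{HN}, and eigenvalues of monodromy are computed from Euler elements in \cite{GGJL}. Extension results like Proposition \ref{extension} are known for Weyl groups, see for example \cite{MSp}. Gobet and Marin \cite{GM} obtain semidirect product decompositions for a related family of algebras under conditions on the parameters.

\section{Background and Definitions}\label{background}

\subsection{Rational Cherednik Algebras and Category $\oscr$}\label{cherednik}
Our sign conventions are those of \cite{LS}. For a reflection $s$, choose $\alpha_s\in\hfr^*$ and $\alpha_s^\vee\in\hfr$ in the images of $1-s$ with $\langle\alpha_s,\alpha_s^\vee\rangle=2$, and write $s\alpha_s=d_s\alpha_s$. The algebra $H=H_c(W,\hfr)$ is generated by $\cplx[\hfr]\rtimes W$ and $S\hfr\rtimes W$ subject to
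$$[y,x]=\langle y,x\rangle-\sum_s c_s\langle\alpha_s,y\rangle\langle x,\alpha_s^\vee\rangle s\qquad(x\in\hfr^*,\ y\in\hfr).$$
It is graded by $\deg x=1$, $\deg y=-1$, $\deg W=0$. It is also filtered by \emph{order}, where $y$ has order $1$ and $x$ and $W$ have order $0$. The associated graded algebra is $\cplx[\hfr\oplus\hfr^*]\rtimes W$. For dual bases $x_i,y_i$ put
$$\zz_W=\sum_s\frac{2c_s}{1-d_s}(1-s),\qquad \eu_W=\sum_ix_iy_i+\zz_W.$$
The commutator with $\eu_W$ defines the grading, and in the Dunkl representation on $\cplx[\hfr]$ this element acts as the Euler vector field. Let $h_\lambda$ be the scalar by which the central element $\zz_W\in\cplx W$ acts on $\lambda\in\irr W$.

We write $\oscr(W)=\oscr_c(W,\hfr)$, and $M_a$ for the generalized $a$-eigenspace of $\eu_W$ on $M$. The following facts are in \cite{GGOR}. The Verma module $\Delta(\lambda)=\cplx[\hfr]\otimes\lambda$ has irreducible head $L(\lambda)$, and its other composition factors are of the form $L(\mu)$ with $\mu>\lambda$. There are enough projectives, and they are free over $\cplx[\hfr]$. The costandard module $\nabla(\lambda)$ has underlying graded space $\cplx[\hfr]\otimes\lambda$ and satisfies $\Hom_H(M,\nabla(\lambda))=\Hom_W(M/\hfr^*M,\lambda)$. We identify $K_0(\oscr(W))\otimes\cplx$ with the class functions on $W$ by $[\Delta(\lambda)]=\lambda$.

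\subsection{Parabolic Induction and Restriction}\label{be}
Let $W'=W_b$ be the stabilizer of $b\in\hfr$. Write $\hfr=\hfr^{W'}\oplus\hfr_{W'}$ and $\oscr(W')=\oscr_c(W',\hfr_{W'})$. We recall the construction of \cite[Section 3]{BE}. For $M\in\oscr(W)$, the completion $\widehat M_b$ at the point $b$ is a module over $H_c(W',\hfr)$, in which $y\in\hfr$ acts by
\begin{equation}\label{dunkl}
1_b\,y\,1_b+\sum_{s\notin W'}\frac{2c_s}{1-d_s}\frac{\langle\alpha_s,y\rangle}{\alpha_s}.
\end{equation}
Here $1_b$ is the idempotent of $b$ in the completion at the orbit $Wb$. The module $\res_bM\in\oscr(W')$ consists of the vectors of $\widehat M_b$ that are killed by $\hfr^{W'}$ and on which $\hfr_{W'}$ acts nilpotently, and $\widehat M_b$ is the completion at $b$ of $\cplx[\hfr^{W'}]\otimes\res_bM$.

The functor $\res_b=\res^W_{W'}$ is exact and has an exact right adjoint $\ind_b=\ind_{W'}^W$. On Grothendieck groups these are restriction and induction of class functions. Also, $\res_bM\neq0$ exactly when $b$ is in the support of $M$.

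\begin{definition}
A \emph{closed family} is a conjugation-stable set $\fcal$ of parabolic subgroups of $W$ such that every parabolic subgroup containing a member of $\fcal$ is in $\fcal$. Let $\oscr_\fcal(W)$ be the Serre subcategory of modules supported on $Z_\fcal=\bigcup_{Q\in\fcal}\hfr^Q$.
\end{definition}

The members of $\fcal$ contained in $W'$ form a closed family for $W'$, which we again call $\fcal$. A module with zero class is zero, so $M\in\oscr_\fcal(W)$ if and only if $[M]$ vanishes on every parabolic subgroup outside $\fcal$. Intersections of parabolic subgroups are parabolic. Hence transitivity and the Mackey formula for finite groups show that
\begin{equation}\label{preserve}
\res_b\oscr_\fcal(W)\subset\oscr_\fcal(W'),\qquad \ind_b\oscr_\fcal(W')\subset\oscr_\fcal(W).
\end{equation}

\subsection{Harish-Chandra Series and Generalized Hecke Algebras}\label{ls-section}
Let $L=L(\tau)\in\oscr(W')$ be finite-dimensional, and let $N_L$ be the stabilizer of $\tau$ in $N=N_W(W')$. The group $I=N_L/W'$ acts on $X=\hfr^{W'}$, and it acts freely on the set $X_{reg}$ of points with stabilizer $W'$. Put $B=\pi_1(X_{reg}/I)$.

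The hyperplanes missing from $X_{reg}$ are the spaces $\hfr^{W''}$, where $W''$ is parabolic and contains $W'$ in corank one. The pointwise stabilizer in $I$ of such a hyperplane is the cyclic group $I_{W''}=(N_L\cap W'')/W'$. Every reflection in $I$ lies in one of these groups, and together they generate $I^{ref}$. Let $T_{W''}\in B$ be a generator of monodromy about $\hfr^{W''}$. Finally put $\hcal(c,W',L,W)=\End(\ind_{W'}^WL)^{opp}$.

\begin{theorem}[{\cite[Sections 3.1--3.3]{LS}}]\label{ls}
(1) If $M$ is irreducible with support $W\hfr^{W'}$, then $\res^W_{W'}M$ is a direct sum of $N$-conjugates of one finite-dimensional irreducible module $L$. One says that $M$ is in the series $(W',L)$. Moreover $\res^W_{W'}\ind_{W'}^WL\cong\bigoplus_{n\in N/W'}{}^nL$.

(2) The functor $KZ_L=\Hom(L,\res^W_{W'}\bullet)$ is an equivalence from the subquotient of $\oscr(W)$ attached to this series to the category of finite-dimensional $\hcal(c,W',L,W)$-modules. It sends $\ind_{W'}^WL$ to the regular module, which has dimension $\#I$.

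(3) Suppose that $\tau$ extends to $N_L$, so that the 2-cocycle of \cite{LS} is trivial, and fix an extension. Then $\hcal(c,W',L,W'')=\cplx[T]/(p_{W''})$, where $T$ is the generator of monodromy and $p_{W''}$ is a monic polynomial of degree $\#I_{W''}$ with $p_{W''}(0)\neq0$. This polynomial depends only on the $I$-orbit of $W''$, and monodromy induces an isomorphism
\begin{equation}\label{presentation}
\cplx B/\langle p_{W''}(T_{W''})\rangle\cong\hcal(c,W',L,W).
\end{equation}
\end{theorem}

\section{Supports Via Twisted Characters}\label{supports}

Our results on supports are proved by induction on the rank. The inductive step produces cosets of reflection groups, so we work with cosets from the start.

\subsection{Twisted Characters}

\noindent\textbf{Notation}: Throughout this section $\gamma\in GL(\hfr)$ is an element of finite order which normalizes $W$ and preserves $c$. It acts on $H$ and fixes $\eu_W$.

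\begin{definition}
A \emph{$\gamma$-module} is a pair $(M,\phi)$, where $M\in\oscr(W)$ and $\phi:M\to M$ is a linear map, not necessarily invertible, with $\phi(um)=\gamma(u)\phi(m)$ for $u\in H$. Its \emph{character} is the function on $W\gamma$ given by
$$\chi_{M,\phi}(w\gamma)=\sum_j(-1)^j\tr\big(w\phi,\ \Tor_j^{\cplx[\hfr]}(\cplx[\hfr]/(\hfr^*),M)\big).$$
\end{definition}

Characters lie in the space $\ccal(W\gamma)$ of $W$-conjugation invariant functions on $W\gamma$. We give this space the product $\langle\xi,\xi'\rangle=\frac1{\#W}\sum_g\xi(g)\overline{\xi'(g)}$, and we extend its elements linearly to $\cplx W\gamma$.

For each $\gamma$-stable $\lambda\in\irr W$ choose an extension $\tilde\lambda$ to the finite group $\langle W,\gamma\rangle$. The restrictions of the $\tilde\lambda$ to $W\gamma$ form an orthonormal basis of $\ccal(W\gamma)$. The group $\langle W,\gamma\rangle$ acts on $\Delta(\lambda)$, $L(\lambda)$ and $\nabla(\lambda)$, which makes them $\gamma$-modules, and $\chi_{\Delta(\lambda)}=\tilde\lambda$. For $\gamma=1$ we have $\chi_{M,\mathrm{id}}=[M]$.

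Call a function of $\gamma$-modules \emph{additive} if it is additive on short exact sequences and linear in $\phi$. The character is an example.

\begin{lemma}\label{devissage}
(1) For each $(M,\phi)$ there are numbers $t_\lambda$ such that $f(M,\phi)=\sum t_\lambda f(L(\lambda))$ for every additive $f$. The sum is over those $\gamma$-stable $\lambda$ for which $L(\lambda)$ is a composition factor of $M$.

(2) The $\chi_{L(\lambda)}$ form a basis of $\ccal(W\gamma)$, and $\chi_{L(\lambda)}-\tilde\lambda$ is a combination of the $\tilde\mu$ with $\mu>\lambda$.

(3) Every additive function is a linear function of $\chi_{M,\phi}$.
\end{lemma}

\begin{proof}
The socle of $M$ is $\phi$-stable, so in (1) we may assume that $M=\bigoplus L_i$ with each $L_i$ irreducible. By linearity we may assume that $\phi$ has a single nonzero matrix entry $L_j\to L_i$. If $i\ne j$, then $\phi$ is zero on $L_i$ and on $M/L_i$, so $f(M,\phi)=0$. If $i=j$, then $L_i=L(\lambda)$ with $\lambda$ stable, and the entry is a multiple of $\gamma$ by Schur's lemma. This proves (1). Applying (1) to the radical of $\Delta(\lambda)$ gives (2), and (3) follows from (1) and (2).
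\end{proof}

By (3), an identity between additive functions can be checked on Verma modules. For example, if $\chi_{M,\phi}=\sum\xi_\lambda\tilde\lambda$, then
\begin{equation}\label{graded}
\sum_a\tr(w\phi,M_a)\,t^a=\frac{\sum_\lambda\xi_\lambda\,t^{h_\lambda}\tilde\lambda(w\gamma)}{\det(1-tw\gamma,\ \hfr^*)}.
\end{equation}
The modules $\nabla(\lambda)$ and $\Delta(\lambda)$ have the same graded traces, so $\chi_{\nabla(\lambda)}=\tilde\lambda$. For $\xi=\sum\xi_\lambda\tilde\lambda$ and real $\theta$ we set
$$\xi^\theta(g)=\xi(e^{2\pi i\theta\zz_W}g)=\sum_\lambda\xi_\lambda e^{2\pi i\theta h_\lambda}\tilde\lambda(g).$$
This is the numerator of \eqref{graded} at $t=e^{2\pi i\theta}$.

\subsection{Twisted Restriction}

\begin{definition}
A \emph{step} is a triple $(g,\theta,b)$ with $g\in W\gamma$, $\theta\in\mathbb Q$, $0\neq b\in\hfr$ and $gb=e^{2\pi i\theta}b$. Put $W'=W_b$, and let $\gamma'$ be the restriction of $e^{-2\pi i\theta}g$ to $\hfr_{W'}$. The \emph{twisted restriction} attached to the step is
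$$\rho:\ccal(W\gamma)\to\ccal(W'\gamma'),\qquad(\rho\xi)(w\gamma')=\xi^\theta(wg)\quad(w\in W').$$
\end{definition}

Since $\hfr^W=0$, the rank of $W'$ is smaller than that of $W$. Write $g=w_0\gamma$. For a $\gamma$-module $(M,\phi)$, the operator $\psi=e^{2\pi i\theta\eu_W}w_0\phi$ is semilinear with respect to $e^{-2\pi i\theta}g\in GL(\hfr)$, and this transformation fixes $b$. Therefore $\psi$ acts on $\widehat M_b$. Formula \eqref{dunkl} is equivariant, so $\psi$ preserves $\res_bM$ and makes it a $\gamma'$-module $(\res_bM,\phi')$.

\begin{lemma}\label{restriction}
We have $\chi_{\res_bM,\phi'}=\rho\chi_{M,\phi}$.
\end{lemma}

\begin{proof}
Both sides are additive, so we may take $M=\Delta(\lambda)$. By the description of $\widehat M_b$ in Section \ref{be}, the module $\res_bM$ is then free over $\cplx[\hfr_{W'}]$, and its fiber at $0$ is the fiber of $M$ at $b$. That fiber is $\lambda$, and $w\psi$ acts on it as $e^{2\pi i\theta h_\lambda}wg$.
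\end{proof}

For a closed family $\fcal$, let $K_\fcal\subset\ccal(W\gamma)$ be the span of the $\chi_{M,\phi}$ with $M\in\oscr_\fcal(W)$. By Lemma \ref{devissage} it has as a basis the $\chi_{L(\lambda)}$ with $L(\lambda)\in\oscr_\fcal(W)$. We use the same symbol for the corresponding subspace of $\ccal(W'\gamma')$.

\begin{proposition}\label{orthogonal}
Every twisted restriction satisfies $\rho(K_\fcal)\subset K_\fcal$ and $\rho(K_\fcal^\perp)\subset K_\fcal^\perp$.
\end{proposition}

\begin{proof}
The first inclusion follows from Lemma \ref{restriction} and \eqref{preserve}.

For the second, let $(P,\phi)$ be a $\gamma$-module with $P$ projective, and let $(M,\psi)$ be a $\gamma^{-1}$-module. We claim that
$$\tr\big(f\mapsto\psi f\phi,\ \Hom_H(P,M)\big)=\frac1{\#W}\sum_{g\in W\gamma}\chi_{P,\phi}(g)\,\chi_{M,\psi}(g^{-1}).$$
Both sides are additive in $(M,\psi)$, so it is enough to take $M=\nabla(\mu)$. Then the Hom space is $\Hom_W(P/\hfr^*P,\mu)$. Since $P$ has no higher Tor, the identity follows by averaging over $W$.

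Now take $M=L(\mu)$ and $\psi=\gamma^{-1}$. The right side becomes $\langle\chi_{P,\phi},\chi_{L(\mu)}\rangle$, because the Tor groups of $L(\mu)$ are representations of a finite group. Hence $\chi_{P,\phi}\in K_\fcal^\perp$ whenever $\Hom(P,\bullet)$ vanishes on $\oscr_\fcal(W)$. Such characters span $K_\fcal^\perp$. Indeed, lifting $\gamma$ from each stable $L(\lambda)$ to its projective cover gives, by the claim, the basis dual to the $\chi_{L(\lambda)}$.

For such a $P$, the functor $\Hom(\res_bP,\bullet)=\Hom(P,\ind_b\bullet)$ is exact, and it vanishes on $\oscr_\fcal(W')$ by \eqref{preserve}. So $\res_bP$ is a projective module of the same kind, and Lemma \ref{restriction} gives $\rho\chi_{P,\phi}\in K_\fcal^\perp$.
\end{proof}

\subsection{Finite-Dimensional Modules}\label{fd-section}
The following observation from linear algebra is also the basis of the induction in \cite{KT}.

\begin{lemma}\label{eigenspace}
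Let $V\subset\hfr^*$ be the eigenspace of $g\in W\gamma$ for an eigenvalue $z$, and let $s\in W$ be a reflection that does not fix $V$ pointwise. Then the $z$-eigenspace of $sg$ has dimension $\dim V-1$.
\end{lemma}

\begin{proof}
Use a Hermitian product invariant under $\langle W,\gamma\rangle$. The equation $sgx=zx$ says that $(g-z)x=z(s^{-1}-1)x$. The left side is in $V^\perp$ and the right side is in $\cplx\alpha_s$. As $\alpha_s\notin V^\perp$, both sides vanish. So the eigenspace is $V^s$.
\end{proof}

\begin{theorem}\label{fd-thm}
A function $\xi\in\ccal(W\gamma)$ is a linear combination of characters of finite-dimensional $\gamma$-modules if and only if
\begin{equation}\label{vanishing}
\xi^\theta(g)=0\quad\text{whenever $g\in W\gamma$ has the eigenvalue $e^{2\pi i\theta}$ on $\hfr$.}
\end{equation}
\end{theorem}

\begin{proof}
For a finite-dimensional module the left side of \eqref{graded} is a finite sum. The numerator therefore vanishes wherever the denominator does, which is \eqref{vanishing}.

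Conversely assume \eqref{vanishing}, and write $\xi=\sum a_\lambda\chi_{L(\lambda)}$. The condition holds for $\theta+k$ for all $k\in\ints$, and distinct characters of $\ints$ are linearly independent. So it holds separately for the part of $\xi$ belonging to each class of $h_\lambda$ modulo $\ints$. We may thus assume that all $h_\lambda$ in the sum lie in $h_0+\ints$.

Let $E$ be the space of expressions $f\gamma$ with $f\in H$ of degree zero, and let $E_d\subset E$ be the subspace where $f$ has order at most $d$. For $u\in E$ define
$$F(u)=\sum_{k\in\ints}t^k\sum_\lambda a_\lambda\tr(u,L(\lambda)_{h_0+k})\ \in\cplx((t)).$$
Given $g\in W\gamma$, choose dual bases $x_i,y_i$ with $g(y_i)=\zeta_iy_i$ and $g(x_i)=\zeta_i^{-1}x_i$. Cyclicity of the trace gives $F(x_ifg)=tF(fgx_i)$ and $F(y_ifg)=t^{-1}F(fgy_i)$ for $f\in H$ of degree $-1$ and $1$ respectively. Moving $g$ to the right, we obtain the first two of the identities
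\begin{align}
(\zeta_i-t)\,F(x_ifg)&=t\,F([f,x_i]g),\label{xrel}\\
(t-\zeta_i)\,F(y_ifg)&=\zeta_i\,F([f,y_i]g),\label{yrel}\\
F(\eu_Wu)&=(t\partial_t+h_0)F(u).\label{eurel}
\end{align}
The third holds because $\eu_W$ is semisimple on $L(\lambda)$. The quotient $E_d/E_{d-1}$ has a basis consisting of the elements $x^\kappa y^\nu g$ with $g\in W\gamma$ and $|\kappa|=|\nu|=d$, the monomials being taken in the eigenbasis of $g$.

\emph{Step 1: $F(g)$ is a Laurent polynomial for $g\in W\gamma$.} By \eqref{graded}, it suffices to show that $\theta\mapsto\xi^\theta(g)$ vanishes to order $k$ wherever $e^{2\pi i\theta}$ is an eigenvalue of $g$ of multiplicity $k$. We have $\frac d{d\theta}\xi^\theta(g)=2\pi i\,\xi^\theta(\zz_Wg)$. So the $j$th derivative is a combination of values $\xi^\theta(wg)$, where $w$ is a product of at most $j$ reflections. For $j<k$ such a $wg$ still has the eigenvalue $e^{2\pi i\theta}$, and \eqref{vanishing} applies.

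\emph{Step 2: there is an integer $D$ such that every $F(u)$ is a rational function of degree at most $D$.} Here the degree is the order of growth at infinity. Choose $D$ that works on $E_0$. A basis element of order $d\geq1$ has the form $x_ifg$ with $[f,x_i]g\in E_{d-1}$. The claim follows from \eqref{xrel} by induction on $d$.

\emph{Step 3: no $F(u)$ has a pole at any $\zeta\in\cplx^\times$.} Let $d\ge1$, and suppose that $F$ is regular at $\zeta$ on $E_{d-1}$. By \eqref{xrel} it has at most a simple pole at $\zeta$ on $E_d$. The residue is a linear form $r$ on $E_d/E_{d-1}$, and we must show that $r=0$.

Let $f=x^\kappa y^\nu$ with $|\kappa|=|\nu|=d$, and put $J=\{i:\zeta_i=\zeta\}$. We prove that $r(fg)=0$ by induction on $\#J$, the multiplicity of $\zeta$ as an eigenvalue of $g$.

Suppose first that $\nu_i>0$ for some $i\notin J$. Modulo $E_{d-1}$ we can write $fg=y_if'g$, where $f'$ has order $d-1$. Then $[f',y_i]g\in E_{d-1}$, and \eqref{yrel} gives $r(fg)=0$. This includes the case $J=\emptyset$.

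Otherwise $\sum_{i\in J}\nu_i=d$. By \eqref{eurel} and \eqref{xrel},
$$(t\partial_t+h_0)F(fg)=F(\zz_Wfg)+\sum_i\frac t{\zeta_i-t}\,F([y_if,x_i]g).$$
Every argument of $F$ in this formula lies in $E_d$. Comparing the coefficients of $(t-\zeta)^{-2}$ gives
$$r(fg)=\sum_{i\in J}r([y_if,x_i]g).$$
By the defining relation of $H$, the element $[y_if,x_i]g$ is congruent modulo $E_{d-1}$ to $(1+\nu_i)fg+\sum_sf_s\,sg$. Here the $f_s$ are polynomials in the $x$'s and $y$'s, and $s$ runs over the reflections with $\langle x_i,\alpha_s^\vee\rangle\ne0$. For $i\in J$, Lemma \ref{eigenspace} shows that $\zeta$ has multiplicity $\#J-1$ for each such $sg$. So $r(f_ssg)=0$ by induction. We are left with
$$r(fg)=(\#J+d)\,r(fg).$$
Since $\#J+d\geq2$, it follows that $r(fg)=0$.

\emph{Step 4: conclusion.} By Steps 2 and 3, the coefficient of $t^k$ in $F(u)$ vanishes for all $k>D$ and all $u\in E$. Suppose that $L(\lambda)$ is infinite-dimensional, and choose $k>D$ with $L(\lambda)_{h_0+k}\neq0$. By the Jacobson density theorem, some $f\in H$ acts as $\gamma^{-1}$ on $L(\lambda)_{h_0+k}$ and as zero on $L(\mu)_{h_0+k}$ for all $\mu\neq\lambda$. We may replace $f$ by its component of degree zero. The coefficient of $t^k$ in $F(f\gamma)$ is then $a_\lambda\dim L(\lambda)_{h_0+k}$, so $a_\lambda=0$.
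\end{proof}

We pass from subspaces to individual modules by the following remark. Let $\Sigma\subset\irr W$, and let $K$ be the span of the $[L(\lambda)]$ with $\lambda\in\Sigma$. Then
\begin{equation}\label{leading}
\tau\in\Sigma\iff K\text{ contains a function of the form }\tau+\sum_{\lambda>\tau}a_\lambda\lambda.
\end{equation}
Indeed $[L(\tau)]$ has this form, and in any function of this form $[L(\tau)]$ occurs with coefficient $1$. Taking $\gamma=1$ in Theorem \ref{fd-thm}, we obtain:

\begin{corollary}\label{fd-cor}
The module $L(\tau)$ is finite-dimensional if and only if the linear system \eqref{criterion} has a solution. The number of finite-dimensional irreducible $H$-modules is $\#\irr W$ minus the rank of the matrix $\big(\lambda(g)e^{2\pi i\theta h_\lambda}\big)$. Its rows are indexed by $\lambda\in\irr W$, and its columns by the pairs $(g,\theta)$ such that $e^{2\pi i\theta}$ is an eigenvalue of $g$.
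\end{corollary}

\begin{remark}\label{ggjl}
Let $\epsilon$ be the character by which the stabilizer of a line in $\hfr$ acts on that line. On this stabilizer, \eqref{criterion} says that $\tau=-\sum a_\lambda\,\lambda\otimes\epsilon^{h_\lambda-h_\tau}$. So each constituent of $\tau$ occurs in some $\lambda\otimes\epsilon^{h_\lambda-h_\tau}$ with $\lambda>\tau$. This consequence is the necessary condition of \cite{GGJL}.
\end{remark}

\subsection{The Support and the Series of an Irreducible Module}

\begin{proposition}\label{iterate}
A function $\xi\in\ccal(W\gamma)$ lies in $K_\fcal$ if and only if it is killed by every composite of twisted restrictions that ends at a parabolic subgroup outside $\fcal$. The empty composite, which ends at $W$, is allowed.
\end{proposition}

\begin{proof}
The space $K_\fcal$ is zero for a subgroup outside $\fcal$, so necessity follows from Proposition \ref{orthogonal}. We prove sufficiency by induction on the rank of $W$, for all $\gamma$ at once.

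If $W\notin\fcal$, the empty composite shows that $\xi=0$. Let $W\in\fcal$. After subtracting an element of $K_\fcal$, which does not affect the hypothesis, we may assume that $\xi\in K_\fcal^\perp$. For each step we have $\rho\xi\in K_\fcal$ by induction, and $\rho\xi\in K_\fcal^\perp$ by Proposition \ref{orthogonal}. Thus $\rho\xi=0$ for every step, which gives \eqref{vanishing}. Finite-dimensional modules lie in $\oscr_\fcal(W)$, so $\xi\in K_\fcal$ by Theorem \ref{fd-thm}.
\end{proof}

We now take $\gamma=1$ and write out these composites.

\begin{definition}
Let $g\in W$ and $r\geq0$, and put $W_0=W$ and $\theta_0=0$. Suppose that for $1\le j\le r$ we are given a rational number $\theta_j$ and a nonzero vector $b_j\in\hfr_{W_{j-1}}$ with $gb_j=e^{2\pi i\theta_j}b_j$, where $W_j$ is the stabilizer of $b_j$ in $W_{j-1}$. We call
$$\beta=\exp\Big(2\pi i\sum_{j=1}^r(\theta_j-\theta_{j-1})\,\zz_{W_{j-1}}\Big)\,g\ \in\cplx W$$
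a \emph{test element of type $W_r$}.
\end{definition}

The elements $\zz_{W_j}$ commute with one another, with $g$, and with $W_r$. Finitely many test elements of a given type span all of them. In fact $e^{2\pi i\zz_{W_{j-1}}}$ is a unit in the center of $\cplx W_{j-1}$, so by the Cayley--Hamilton theorem it suffices to take $0\le\theta_j-\theta_{j-1}<\#\irr W_{j-1}$.

\begin{theorem}\label{support-thm}
Let $\fcal$ be a closed family. The span of the classes of the irreducible modules supported on $Z_\fcal$ is
$$K_\fcal=\{\xi:\ \xi(\beta)=0\text{ for all test elements $\beta$ of type outside }\fcal\}.$$
In particular, $L(\tau)$ is supported on $Z_\fcal$ if and only if the linear system
$$\tau(\beta)+\sum_{\lambda>\tau}a_\lambda\lambda(\beta)=0\qquad(\beta\text{ of type outside }\fcal)$$
has a solution. The number of irreducible modules not supported on $Z_\fcal$ is the rank of the matrix $(\lambda(\beta))$, where $\lambda\in\irr W$ and $\beta$ has type outside $\fcal$.
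\end{theorem}

\begin{proof}
By induction on $r$, a composite $\rho$ of $r$ twisted restrictions is described by data $(g,b_j,\theta_j)$ as in the definition. It ends at the coset $W_r\gamma_r$, where $\gamma_r$ is the restriction of $e^{-2\pi i\theta_r}g$ to $\hfr_{W_r}$, and
\begin{equation}\label{composite}
(\rho\xi)(w\gamma_r)=\xi(w\beta)\qquad(w\in W_r).
\end{equation}
Indeed, a further step consists of an element $w\gamma_r$ of this coset, an angle $\theta_{r+1}-\theta_r$ and an eigenvector $b_{r+1}$. It replaces $g$ by $wg$, which has the same eigenvalues on $b_1,\dots,b_r$, and it introduces the factor $e^{2\pi i(\theta_{r+1}-\theta_r)\zz_{W_r}}$. All data arise in this way, and $w\beta$ is again a test element of type $W_r$. The theorem now follows from Proposition \ref{iterate} and \eqref{leading}.
\end{proof}

To separate the series with a given support, fix $W'$, and let $\fcal$ consist of the parabolic subgroups that contain a conjugate of $W'$. Let $\fcal^\circ\subset\fcal$ be obtained by removing the conjugates of $W'$. Let $U\subset\irr W'$ be an $N_W(W')$-stable set such that $\mu\in U$ and $\mu'>\mu$ imply $\mu'\in U$. Denote by $K_U$ the span of $K_{\fcal^\circ}$ and the classes of the members of the series $(W',L(\mu))$ with $\mu\in U$. Let $e_\mu\in\cplx W'$ be the central idempotent of $\mu$.

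\begin{theorem}\label{series-thm}
The space $K_U$ consists of those $\xi\in K_\fcal$ for which $\xi(e_\mu\beta)=0$ for all $\mu\notin U$ and all test elements $\beta$ of type $W'$.

Consequently, let $L(\mu)\in\oscr(W')$ be finite-dimensional, and put $U=\{\mu':\mu'>\mu\}$ and $U^+=U\cup N_W(W')\mu$. Then $L(\tau)$ is in the series $(W',L(\mu))$ if and only if $K_{U^+}$ contains a function $\tau+\sum_{\lambda>\tau}a_\lambda\lambda$ and $K_U$ does not.
\end{theorem}

\begin{proof}
Write $\xi\in K_\fcal$ as $\xi_0+\sum_L\xi_L$. Here $\xi_0\in K_{\fcal^\circ}$, the module $L$ runs over representatives of the series with parabolic subgroup $W'$, and $\xi_L$ is a combination of members of the series $(W',L)$.

Let $\rho$ be a composite ending at $W'$. Then $\rho\xi_0=0$. By Lemma \ref{restriction}, Lemma \ref{devissage}(1) and Theorem \ref{ls}(1), the function $\rho\xi_L$ is a combination of characters of conjugates of $L$.

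By \eqref{composite}, the condition in the theorem says that every such $\rho\xi$ is in the span of the $\tilde\mu$ with $\mu\in U$. By Lemma \ref{devissage}(2) this is also the span of the $\chi_{L(\mu)}$ with $\mu\in U$. So the condition holds if and only if $\rho\xi_L=0$ for all $\rho$ and all $L$ whose lowest weight is not in $U$.

If $\rho\xi_L=0$ for all $\rho$, then $\xi_L$ vanishes on the test elements of type $W'$, and hence on their conjugates. Theorem \ref{support-thm} then gives $\xi_L\in K_{\fcal^\circ}$, so $\xi_L=0$. This proves the first statement. The second follows from \eqref{leading}, since $h_\mu$ is constant on $N_W(W')$-orbits.
\end{proof}

\section{The Generalized Hecke Algebras}\label{hecke}

\noindent\textbf{Notation}: We fix $W'$ and a finite-dimensional module $L=L(\tau)\in\oscr(W')$, and we use the notation of Section \ref{ls-section}.

\subsection{Triviality of the Cocycle}
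We use two standard facts \cite[Corollaries 11.22 and 11.31]{Is}. A stable irreducible character of a normal subgroup extends if the quotient is cyclic, and it extends if it extends to the preimage of every Sylow subgroup of the quotient.

We also use the determination of normalizers in \cite[3.13]{BMM}, recalled in \cite[Section 3]{MM}. For an irreducible reflection group $R\subset GL(V)$, the group $N_{GL(V)}(R)/\cplx^\times R$ is cyclic, with three exceptions. It is $S_3$ for $G(2,2,4)$ and $G(4,2,2)$, and it is the alternating group of degree four for $G(3,3,3)$.

\begin{proposition}\label{extension}
Let $G\subset GL(V)$ be a finite group, and let $R$ be a normal subgroup generated by reflections. Every $G$-stable irreducible character $\nu$ of $R$ extends to $G$.
\end{proposition}

\begin{proof}
Write $R=\prod R_i$, with $R_i$ acting irreducibly on $V_i$, and write $\nu=\bigotimes\nu_i$. The group $G$ permutes the $V_i$. Let $G_i$ be the stabilizer of $V_i$. Suppose that $\nu_i$ extends to the image of $G_i$ in $GL(V_i)$. Inflate the extension to $G_i$ and apply tensor induction to $G$. The result restricts to $R$ as the product of the $\nu_j$ over the orbit of $i$. Taking the product over all orbits, we obtain an extension of $\nu$. So we may assume that $R$ is irreducible.

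Let $Z$ be the group of scalars in $G$. Extending the central character of $\nu$ to $Z$ gives a $G$-stable extension of $\nu$ to $ZR$. The quotient $G/ZR$ embeds in $N_{GL(V)}(R)/\cplx^\times R$. Unless $R=G(3,3,3)$, its Sylow subgroups are therefore cyclic, and $\nu$ extends to $G$.

The group $R=G(3,3,3)$ has order $54$. It has the two linear characters $\det^a$, and the four characters $V\otimes\det^a$ and $V^*\otimes\det^a$ of degree $3$, where $a=0,1$. All of these extend to $GL(V)$. Its quotient by the center is $(\ints/3)^2\rtimes\{\pm1\}$, which has four quotients isomorphic to $S_3$. These give four characters of degree $2$, and the list is complete because $2+4\cdot9+4\cdot4=54$. If $\nu$ has degree $2$, then $G$ acts on $R/\ker\nu\cong S_3$. The resulting homomorphism $G\to\mathrm{Aut}(S_3)=S_3$ extends $R\to S_3$, so $\nu$ extends.
\end{proof}

In particular $\tau$ extends to $N_L$. We fix an extension $\hat\tau$. It defines an action of $N_L$ on $L$, and it fixes the polynomials $p_{W''}$ of Theorem \ref{ls}(3).

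\subsection{Structure of the Endomorphism Algebra}
Put $\Gamma=I/I^{ref}$. Let $\mathsf H_q(I^{ref})$ be the Hecke algebra \cite{BMR} of the reflection group $I^{ref}$ in which the generator of monodromy about a reflection hyperplane $\hfr^{W''}$ satisfies the polynomial $p_{W''}$, with the variable rescaled so that $1$ is a root. We make the same rescaling for all hyperplanes in an $I$-orbit.

\begin{theorem}\label{hecke-thm}
For every complex reflection group $W$, every $c$ and every pair $(W',L)$, the presentation \eqref{presentation} holds. There is an action of $\Gamma$ on $\mathsf H_q(I^{ref})$ by algebra automorphisms such that
$$\hcal(c,W',L,W)\cong\Gamma\ltimes\mathsf H_q(I^{ref}).$$
The members of the series $(W',L)$ are in bijection with the pairs $(S,E)$, where $S$ runs over representatives of the $\Gamma$-orbits of irreducible $\mathsf H_q(I^{ref})$-modules and $E$ is an irreducible representation of the stabilizer $\Gamma_S$.
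\end{theorem}

\begin{proof}
The first statement follows from Proposition \ref{extension} and Theorem \ref{ls}(3). Write $\hcal=\hcal(c,W',L,W)$.

We first normalize the relations. For an $I$-orbit of hyperplanes $\hfr^{W''}$ in $X$, the $\#I$-th power of the product of their equations is a function $X_{reg}/I\to\cplx^\times$. Its winding number is a homomorphism $B\to\ints$. This homomorphism is positive on the $T_{W''}$ in the given orbit and zero on the others. Hence there is a character $\omega:B\to\cplx^\times$ with any prescribed $I$-invariant values on the $T_{W''}$. Applying the automorphism $\sigma\mapsto\omega(\sigma)\sigma$ of $\cplx B$, we may assume that all the $p_{W''}$ have the root $1$. In particular $T_{W''}=1$ in $\hcal$ when $I_{W''}$ is trivial.

The relations in \eqref{presentation} lie in the group algebra of $B^0=\pi_1(X_{reg}/I^{ref})$, a normal subgroup of $B$ with quotient $\Gamma$. Therefore $\hcal=\bigoplus_{\delta\in\Gamma}\hcal_\delta$ is $\Gamma$-graded, and each component contains a unit. Setting $T_{W''}=1$ for trivial $I_{W''}$ turns $B^0$ into the braid group of $I^{ref}$, by \cite[Proposition A1]{BMR}. So the identity component is $A=\mathsf H_q(I^{ref})$.

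Let $S$ be an irreducible $A$-module. Let $I_S\subset I$ be the preimage of its stabilizer $\Gamma_S$, and put $\hcal_S=\bigoplus_{\delta\in\Gamma_S}\hcal_\delta$. We claim that $S$ extends to $\hcal_S$. Since $q$ is $I$-invariant, there is an $I$-invariant parameter $c'$ for $I^{ref}$ whose KZ functor takes values in $A$-modules. This functor is a bijection from the irreducible modules of full support in $\oscr_{c'}(I^{ref},X)$ to the irreducible $A$-modules \cite{GGOR,Lo1}, and it commutes with twisting by $I$. So $S=KZ(L_{c'}(\nu))$ for an $I_S$-stable $\nu\in\irr I^{ref}$. By Proposition \ref{extension}, $\nu$ extends to $I_S$. Then $L_{c'}(\nu)$ restricts to an $I_S$-equivariant local system on $X_{reg}$. Its monodromy is a representation $\widetilde S$ of $\pi_1(X_{reg}/I_S)$ that extends $S$, and hence an $\hcal_S$-module. This proves the claim.

By Clifford theory, the irreducible $\hcal$-modules are exactly the modules $\hcal\otimes_{\hcal_S}(\widetilde S\otimes E)$. With Theorem \ref{ls}(2), this gives the last statement.

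It remains to split the grading. In characteristic zero we have $\rad\hcal_S=(\rad A)\hcal_S$. So the projective cover $\widetilde P_S$ of $\widetilde S$ restricts to the projective cover of $S$ over $A$. Summing over orbit representatives, we see that
$$Y=\bigoplus_S\big(\hcal\otimes_{\hcal_S}\widetilde P_S\big)^{\oplus\dim S}$$
is an $\hcal$-module that is free of rank one over $A$. Let $v$ be a free generator. Since $\hcal_\delta$ contains a unit, the map $\hcal_\delta\to Y$, $u\mapsto uv$, is bijective. So there is a unique $u_\delta\in\hcal_\delta$ with $u_\delta v=v$. Uniqueness gives $u_1=1$ and $u_\delta u_{\delta'}=u_{\delta\delta'}$. Thus $\hcal=\bigoplus_\delta u_\delta A=\Gamma\ltimes A$.
\end{proof}

The action of $\Gamma$ agrees, up to inner automorphisms, with the one given by conjugation in $B$. We do not claim that it is by diagram automorphisms.

\subsection{A Formula for the Parameters}
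The polynomial $p_{W''}$ is computed inside $W''$. So we may assume that $W'$ has corank one in $W$, and we write $p=p_W$. Then $X$ is a line and $I$ is cyclic, say of order $m$. Let $\epsilon$ be the character of $N_L$ on $X$, and choose $g\in N_L$ with $\epsilon(g)=e^{2\pi i/m}$ and $0\ne b\in X$.

Let $T_g$ be the operator on $\res_bM$ given by parallel transport along the arc $e^{2\pi is/m}b$, $0\le s\le1$, followed by $g^{-1}$. The generator $T$ acts on $KZ_L(M)$ by $f\mapsto T_gfg$. For $W'=1$ and $W=S_2$ this convention gives the relation $(T-1)(T+e^{-2\pi ic})=0$ used in \cite{LS}.

\begin{theorem}\label{parameter-thm}
Let $\eta=\tau+\sum_{\mu>\tau}a_\mu\mu$ be any solution of \eqref{criterion} for the group $W'$, for example $\eta=[L]$. Then
$$p(T)=\prod_{\lambda\in\irr W}\ \prod_{j=0}^{m-1}\Big(T-e^{2\pi i(h_\tau-h_\lambda-j)/m}\Big)^{\langle\ind_{W'}^W\eta,\,\lambda\rangle\,\langle\lambda|_{N_L},\,\hat\tau\epsilon^j\rangle},$$
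where the exponents of equal factors are to be added first.
\end{theorem}

\begin{proof}
Let $M=\ind_{W'}^WL$. Its localization along $X_{reg}$ is a module over $H_c(W',\hfr_{W'})\otimes D(X_{reg})$, and the $D$-module structure defines the parallel transport \cite[Section 2.5]{LS}. Let $v$ be a linear coordinate on $X$. The identification of algebras involved is compatible with the Dunkl representations, in which the Euler elements are Euler vector fields. Hence
$$v\partial_v=\eu_W-\eu_{W'}.$$
Call this operator $\Theta$. It is locally finite, and for any section $\sigma$ the flat section with the same value at $b$ is $(v/v(b))^{-\Theta}\sigma$. Therefore $T_g$ is induced by $g^{-1}e^{-2\pi i\Theta/m}$.

Fix $k\in\ints$, and consider the step $(g^k,k/m,b)$ applied to $(M,\mathrm{id})$. By the previous paragraph, the operator $\phi'$ of Lemma \ref{restriction} is
$$\phi'=e^{2\pi ik\,\eu_{W'}/m}\,T_g^{-k}.$$
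On the $L$-isotypic part $L\otimes KZ_L(M)$ of $\res_bM$ it equals $(e^{2\pi ik\,\eu_{W'}/m}g^k)\otimes T^{-k}$. The other summands of $\res_bM$ are conjugates $L(\mu)$ of $L$ with $\mu\ne\tau$ and $h_\mu=h_\tau$. By Lemma \ref{devissage} their characters do not involve $\tilde\tau$. Extracting the $\tau$-term in Lemma \ref{restriction}, we find that
\begin{equation}\label{trace}
e^{2\pi ikh_\tau/m}\tr(T^{-k},KZ_L(M))=\frac1{\#W'}\sum_{w\in W'}\xi^{k/m}(wg^k)\,\overline{\hat\tau(wg^k)},
\end{equation}
where $\xi=\ind_{W'}^W[L]$.

By Theorem \ref{fd-thm}, the difference $\eta-[L]$ is a combination of classes of finite-dimensional modules $L(\mu)$ with $\mu>\tau$. For such a module the composition factors of $\res_b\ind_bL(\mu)$ are conjugates of $L(\mu)$, whose lowest weights are greater than $\tau$. By Lemmas \ref{restriction} and \ref{devissage}, the right side of \eqref{trace} vanishes for $\xi=\ind_{W'}^W[L(\mu)]$. So \eqref{trace} also holds with $\xi=\ind_{W'}^W\eta$.

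The $\tau$-isotypic part of $\lambda|_{N_L}$ is a direct sum of representations $\hat\tau\epsilon^j$. Consequently \eqref{trace} reads
$$\tr(T^{-k},KZ_L(M))=\sum_{\lambda,j}\langle\ind_{W'}^W\eta,\lambda\rangle\,\langle\lambda|_{N_L},\hat\tau\epsilon^j\rangle\,e^{2\pi ik(h_\lambda-h_\tau+j)/m}.$$
Since $KZ_L(M)$ is the regular module $\cplx[T]/(p)$, the left side is the sum of the $(-k)$th powers of the roots of $p$. The identity holds for all $k\in\ints$, so the multiplicities of the roots are as stated.
\end{proof}

\subsection{Examples}

\subsubsection{The group $S_3$}
The characters $\mathrm{triv},\hfr,\mathrm{sgn}$ have $h_\lambda=0,3c,6c$. Take $\tau=\mathrm{triv}$ in \eqref{criterion}. The equations with $\zeta=1$ force $a_\hfr=-1$ and $a_{\mathrm{sgn}}=1$, so $3c$ is a positive integer. The equation with $\zeta=-1$ is then automatic. The 3-cycles give $1+\zeta^{3c}+\zeta^{6c}=0$ for the primitive cube roots of unity $\zeta$. Thus $L(\mathrm{triv})$ is finite-dimensional exactly when $c$ is positive with denominator $3$, as in \cite{BEG}.

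\subsubsection{The inclusion $S_2\times S_2\subset S_4$ at $c=1/2$}
Take $\tau$ and $\hat\tau$ trivial, and $\eta=(\mathrm{triv}-\mathrm{sgn})^{\otimes2}$. Then $m=2$, and
$$\ind\eta=(4)-(3,1)+2(2,2)-(2,1,1)+(1^4).$$
The character $\hat\tau$ occurs in $(4)$ and $(2,2)$, where $h_\lambda=0$ and $3$. The character $\hat\tau\epsilon$ occurs in $(3,1)$, where $h_\lambda=2$. So $p=(T-1)(T+1)^2(T+1)^{-1}=T^2-1$, in agreement with \cite[Section 4.3]{LS}.

\subsubsection{The group $G_4$}
Let $W'$ be a reflection subgroup of order $3$, with characters $\tau,\mu,\nu$ labeled so that $[L]=\tau-\mu$. Here $N_L=W'\times\{\pm1\}$, and we let $\hat\tau$ be trivial on $-1$.

Two constituents of $\ind[L]$ contain $\tau$, each with coefficient $1$. One is linear, with $h_\lambda=4h_\tau$ and $j=0$. The other is two-dimensional and restricts to $\tau+\nu$, with $h_\lambda=2h_\tau+2h_\nu$ and $j=1$. Hence
$$p=\big(T-e^{-3\pi ih_\tau}\big)\big(T+e^{-\pi i(h_\tau+2h_\nu)}\big).$$
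The series $(W',L)$ has one member if $h_\tau-h_\nu\in\frac12+\ints$, and two members otherwise.

\subsubsection{Dependence on $L$}
It is observed in \cite[Remark 4.2.15]{LS} that the parameters did not depend on $L$ in any case computed there. In general they do. Take $B_8\subset B_9$, with $c_1=13/18$ on the sign changes and $c_2=1/9$ on the other reflections. Let $\tau$ be the bipartition whose first component is a rectangle with $r$ rows of length $a$ and whose second component is empty, where $(a,r)=(8,1)$ or $(2,4)$.

In both cases $\eta=\tau\otimes\sum_i(-1)^i\Lambda^i\hfr_{W'}$ solves \eqref{criterion}. In the first case $h_{\Lambda^i}=3i$, so the equations read $\det(1-\zeta^3g)=0$. They hold because the set of eigenvalues of a signed permutation is closed under odd powers. In the second case $1-2c_1-2c_2(a-r)=0$. So $\tau$ is itself a module on which all $x$ and $y$ act by zero, and $\eta$ is its class.

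Adding a box to the second component of $\tau$ gives a character with coefficient $1-1=0$ in $\ind\eta$. Adding either of the two addable boxes to the rectangle gives coefficient $1$, with the same $j$ for both. These boxes have contents $a$ and $-r$, so the ratio of the two roots of $p$ is $e^{\pm2\pi ic_2(a+r)}$. This equals $1$ for $(8,1)$ and is a primitive cube root of unity for $(2,4)$. Thus the first series has one member and the second has two.

\end{document}
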